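\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cusp}{\mathfrak{c}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Cat}{\mathcal{C}}
\newcommand{\Leaf}{\mathcal{L}}
\newcommand{\Spr}{\mathcal{P}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\eu}{\mathsf{eu}}
\newcommand{\CC}{\mathsf{CC}}
\newcommand{\WC}{\mathfrak{WC}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\VA}{\operatorname{V}}
\newcommand{\HC}{\operatorname{HC}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
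\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\title[Support filtrations for quantized symplectic resolutions]{Support filtrations for quantized symplectic resolutions: cell projectors and Borcherds algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine the filtration by dimension of support on the Grothendieck group of a quantized Nakajima quiver variety. The quiver (loops are allowed), the framing and the dimension of support are arbitrary. The answer is a branching rule for a Borcherds subalgebra of the Maulik-Okounkov Lie algebra, in which every imaginary simple root raises the dimension of support by an explicit amount. The proof uses the perversity of wall-crossing functors and a result that we establish for all conical symplectic resolutions: the support filtration is split by central idempotents in the Grothendieck ring of Harish-Chandra bimodules.
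\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with the sizes of modules over quantized symplectic resolutions. Let $\rho:X\rightarrow Y$ be a conical symplectic resolution of dimension $2n$, and let $\A_\lambda$ be a quantization of $\C[Y]$ for which derived localization holds. For a finitely generated $\A_\lambda$-module $M$, the associated variety of $\A_\lambda/\Ann M$ is a union of symplectic leaves. We write $\s(M)$ for one half of its dimension. The classes of the modules with $\s(M)\leqslant i$ span a subspace $F_i\subset K_0(\A_\lambda\operatorname{-mod})$, and we call $F_0\subset\ldots\subset F_n$ the {\it support filtration}. Its bottom term counts the finite dimensional irreducible representations.

Etingof, \cite{E}, asked to compute this filtration for the symplectic reflection algebras of wreath products. Guided by ideas of Bezrukavnikov and Okounkov, he conjectured an answer in terms of the basic representation of an affine Lie algebra. Shan and Vasserot, \cite{SV}, treated the analogous problem for cyclotomic categories $\mathcal{O}$, and Losev, \cite{Gies}, did this for the categories $\mathcal{O}$ of Gieseker varieties. Bezrukavnikov and Losev, \cite{BL}, proposed a formula for the term $F_0$ for any quiver without loops and proved it in finite type and for wreath products. In \cite{perv}, Losev showed that wall-crossing functors are perverse and deduced the formula for $F_0$ for all affine quivers.

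Our main result, Theorem \ref{Thm:main}, describes all terms of the filtration for all quivers and framings. Let $\g$ be the Maulik-Okounkov Lie algebra of a quiver. It acts on the sum $\V$ of the cohomology spaces of the quiver varieties $X(v,w)$ with a given framing $w$. Call a dimension vector $\beta$ {\it integral} if $\lambda\cdot\beta\in\Z$. The Cartan subalgebra and the integral root spaces form a Borcherds algebra $\g_\lambda\subset\g$. To an integral positive root $\beta$ we assign the number
\begin{equation}\label{eq:weight}
\s_\lambda(\beta):=\begin{cases}1-\frac{1}{2}(\beta,\beta),&(\beta,\beta)\neq 0,\\
\max\{l\in\Z_{>0}\,|\,\beta/l\text{ is an integral dimension vector}\},&(\beta,\beta)=0.\end{cases}
\end{equation}
Give a $\g_\lambda$-highest weight vector in $H^*(X(v,w))$ the degree $\frac12\dim X(v,w)$, and give a Chevalley generator of $\g_\lambda$ of weight $-\beta$ the degree $\s_\lambda(\beta)$. The theorem says that this defines a grading on $\V$ and that this grading computes the support filtration. The Poincar\'e series is then given by a deformed Weyl-Kac-Borcherds formula whose only input is the values of the Kac polynomials at $1$ and the Euler characteristics of quiver varieties, Corollary \ref{Cor:series}. Only real roots contribute to $F_0$, where the theorem reduces to the formula proposed in \cite{BL}. The higher terms involve the imaginary roots, and for a wild quiver most of these are hyperbolic.

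Our second result, Theorem \ref{Thm:proj}, holds for every conical symplectic resolution. It says that $F_i$ is the image of a central idempotent in the Grothendieck ring of Harish-Chandra bimodules, and that $F_i$ is the $K_0$ of the category of modules with $\s(M)\leqslant i$. For enveloping algebras, the existence of such idempotents reflects Lusztig's isomorphism between the group algebra of the Weyl group and the asymptotic ring, \cite{Lu}. In general no group algebra is available. We replace it with the monodromy of bimodules along symplectic leaves and a positivity property of equivariant Euler forms.

Several ideas are borrowed. The monodromy is obtained by integrating Hamiltonian vector fields, as in \cite{BG}, and it plays the role of the equivariant restriction functors of \cite{HC,sraco}. The use of Hochschild classes in Proposition \ref{Prop:pos} follows the unpublished argument of Baranovsky and Ginzburg for the injectivity of the characteristic cycle map, see \cite{BL}. Proposition \ref{Prop:walls} extends to all supports the factorization of the long wall-crossing functor used in \cite{BL,perv}. The Lie algebra enters through the classical $r$-matrix of \cite{MO}. We show that its integral components are characteristic cycles of bimodules, which gives a substitute for Webster's functors for imaginary roots.

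Section \ref{S_prelim} collects known facts. In Section \ref{S_proj} we construct the idempotents and combine them with the perversity of wall-crossing functors. Section \ref{S_quiver} deals with quiver varieties.

\section{Preliminaries}\label{S_prelim}
\subsection{Quantizations and Harish-Chandra bimodules}\label{SS_HC}
We use the terminology of \cite{perv}. Grothendieck groups are complexified unless stated otherwise. Let $\rho:X=X^\theta\rightarrow Y$ be a conical symplectic resolution of dimension $2n$ whose form has weight $d$. We assume that $Y$ has conical slices, \cite[Definition 3.2]{perv}. This is classical for quiver varieties and is proved in general in \cite{XZ}.

We have the quantizations $\A_\lambda^\theta$ of $X$ and their global sections $\A=\A_\lambda$. We say that $\lambda$ is {\it regular} if derived localization holds for $(\lambda,\theta)$. We say that it is {\it dominant} if abelian localization holds for $(\lambda,\theta)$ and for $(-\lambda,-\theta)$. Adding a large multiple of an ample class makes any $\lambda$ dominant, \cite[Corollary 2.8]{perv}. Regular parameters with integral difference give algebras that are derived equivalent via a complex of Harish-Chandra (HC) bimodules. Such an equivalence preserves the support filtration, see (\ref{eq:tor}). So we assume that all parameters are dominant, and we move them further into the ample cone when needed.

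Let $y$ be a point in a leaf $\Leaf$ and let $U:=T_y\Leaf$. For a HC bimodule $\B$ with a good filtration, let $\B_\hbar$ be its Rees bimodule and $\widehat{\B}$ the completion of $\B_\hbar$ at $y$. The latter carries the Euler derivation $\eu$ and the operators $D_a:=\hbar^{-d}[a,\cdot]$, $a\in\widehat{\A}$. By \cite[Sections 3.2, 3.3]{perv}, we can embed $U$ into $\widehat{\A}$ so that $\widehat{\A}$ and $\widehat{\B}$ become the completed tensor products of the Weyl algebra of $U$ with the centralizers $\widehat{\underline{\A}}$ and $\widehat{\underline{\B}}$ of $U$. The algebra $\widehat{\underline{\A}}$ is the completed Rees algebra of a quantization $\underline{\A}$ of the slice. Its grading comes from a derivation of the form $\underline{\eu}=\eu-D_a$. This gives the restriction functor $\B\mapsto\B_\dagger$. It is exact, it restricts associated varieties to the slice, and it intertwines Tor's and Ext's, \cite[Lemmas 3.5, 3.6]{perv}. Abelian localization is inherited by $\underline{\A}$, by \cite[Lemma 2.7, Proposition 3.8]{perv}.

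Let $\Upsilon$ be a subspace of the parameter space. We write $\A_{\lambda+\Upsilon}$ for the family of quantizations over $\lambda+\Upsilon$, and $X_\zeta\rightarrow Y_\zeta$, $\zeta\in\Upsilon$, for the fibers of the corresponding classical family.

\begin{Lem}\label{Lem:fam}
Let $\B$ be a HC $\A_{\lambda+\Upsilon}$-bimodule. For Zariski generic $\lambda'\in\lambda+\Upsilon$ and $\zeta\in\Upsilon$, we have $\dim\VA(\B_{\lambda'})=\dim(\VA(\B)\cap Y_\zeta)$.
\end{Lem}
\begin{proof}
Apply \cite[Lemma 2.6]{perv} to $\B_\dagger$. We see that $\Leaf\subset\VA(\B_{\lambda'})$ if and only if $\Leaf$ lies in a component of $\VA(\B)$ dominating $\Upsilon$. Near $y$, such a component is the product of $\Leaf$ and a subvariety of the slice. This gives $\leqslant$. The opposite inequality is the semicontinuity of the dimension of fibers.
\end{proof}

\subsection{Steinberg bimodules and characteristic cycles}\label{SS_CC}
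Let $X\rightarrow Y$ and $X'\rightarrow Y'$ be two resolutions with quantizations $\A,\A'$. Suppose we are given finite $\C^\times$-equivariant morphisms from $Y,Y'$ to an affine cone $\tilde{Y}$. By a {\it Steinberg bimodule} we mean a finitely generated $\A'$-$\A$-bimodule $\B$ with $\VA(\B)\subset Y'\times_{\tilde Y}Y$. HC bimodules are an example. Such a bimodule is finitely generated on either side. So the quotients by its left and right annihilators both have GK dimension $2\s(\B):=\dim\VA(\B)$. We have
\begin{equation}\label{eq:tor}
\s(\Tor_j^{\A}(\B,M))\leqslant\min(\s(\B),\s(M)).
\end{equation}
Indeed, this Tor is killed by a product of the left annihilators of the Steinberg bimodules $\Tor_q^{\A}(\B,\A/\Ann M)$.

Let $\Spr,\Spr'$ be the direct images to $\tilde Y$ of the constant perverse sheaves on $X,X'$. They are semisimple perverse sheaves, and $\Hom(\Spr,\Spr')$ is the space of half-dimensional cycles on $X'\times X$ supported on $X'\times_{\tilde Y}X$, \cite[Section 8.9]{CG}. The derived localization of $\B$ has a characteristic cycle $\CC(\B)\in\Hom(\Spr,\Spr')$. We use the following standard properties, see \cite[Section 6]{BPW} and \cite{BL}.
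\begin{itemize}
\item[(CC1)] $\CC$ is additive and takes derived tensor products to compositions.
\item[(CC2)] Passing to the associated graded sheaf and taking the Chern character give isomorphisms $K_0(\A\operatorname{-mod})\cong K_0(X)\cong H^*(X)$. (This uses the tilting generator of \cite{Ka}.) Filter $K_0$ by the degree of the leading term of the Chern character. Then $\B\otimes^L_\A\bullet$ respects the filtrations, up to a shift, and acts on the leading terms by $\CC(\B)$.
\item[(CC3)] A family $\B$ over $\lambda+\Upsilon$ has a characteristic cycle $\CC_\zeta(\B)$ on $X'_\zeta\times X_\zeta$ for generic $\zeta\in\Upsilon$. Its specialization to $\zeta=0$ is $\CC(\B_{\lambda'})$ for Zariski generic $\lambda'$. Specialization of cycles respects compositions.
\end{itemize}
In particular, specializing the diagonal from an affine fiber identifies the sheaves $\Spr$ for different $\theta$. Under this identification, translation and wall-crossing bimodules have $\CC=1$.

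\subsection{Wall-crossing functors}\label{SS_WC}
Let $\Upsilon$ be a wall. There are ideals $\I^\Upsilon_i\subset\A_{\lambda+\Upsilon}$ whose Weil generic specialization is the minimal ideal $\I$ with $\s(\A/\I)\leqslant i$. After an integral shift along $\Upsilon$, we may assume that $\lambda$ is Zariski generic in $\lambda+\Upsilon$. The modules killed by $\I^\Upsilon_{i,\lambda}$ then form a Serre subcategory $\Cat_i^\Upsilon$. Wall-crossing functors are right exact derived equivalences given by HC bimodules. The next two statements are contained in \cite[Theorem 3.1]{perv}, and the third is from \cite[Section 6.4]{BPW}.
\begin{itemize}
\item[(W1)] The functor $\WC$ between two chambers adjacent along $\Upsilon$ identifies the categories of complexes with homology in $\Cat_i^\Upsilon$. For $M\in\Cat_i^\Upsilon$, we have $H_k(\WC M)=0$ for $k<n-i$ and $H_k(\WC M)\in\Cat^\Upsilon_{i-1}$ for $k>n-i$.
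\item[(W2)] If $\s(M)\leqslant i$, then $H_k(\WC_{-\theta\leftarrow\theta}M)=0$ for $k<n-i$.
\item[(W3)] $\WC_{-\theta\leftarrow\theta}$ is the composition of the functors from (W1) along any shortest gallery.
\end{itemize}

\subsection{Quiver varieties}\label{SS_quiver}
Let $Q$ be any finite quiver and let $(\cdot,\cdot)$ be its symmetrized Tits form. Set $p(\beta):=1-\frac12(\beta,\beta)$. We write $X(v,w)$ for the Nakajima variety with a generic stability condition. If it is nonempty, its dimension is $2n(v)$, where $n(v):=w\cdot v+p(v)-1$. It deforms over $\p:=\C^{Q_0}$, which surjects onto $H^2$, \cite{MN}. Every wall has the form $\alpha^\perp$ for a primitive root $\alpha\leqslant v$. As in \cite[Section 2.3]{perv}, we define $\A_\lambda(v,w)$, $\lambda\in\p$, by using the quantum comoment map $x\mapsto x_R$.

A point $y\in Y_\zeta$ has a representation type $(v_0;\beta_1,k_1;\ldots;\beta_l,k_l)$. Here $v=v_0+\sum k_j\beta_j$, and the $\beta_j$ are roots orthogonal to $\zeta$. The slice quiver has vertices $1,\ldots,l$, with $p(\beta_j)$ loops at $j$ and $-(\beta_i,\beta_j)$ edges between $i$ and $j$. Put $\underline{v}_j=k_j$ and $\underline{w}_j=w\cdot\beta_j-(v_0,\beta_j)$. Near $\rho^{-1}(y)$, the family over $\p$ is the product of $\C^{2n(v_0)}$ and the pull-back of the family for $\underline{X}=X(\underline{v},\underline{w})$ under $\zeta'\mapsto(\zeta'\cdot\beta_j)_j$. The same holds for completed quantizations, with slice parameter $\underline{\lambda}_j\in\lambda\cdot\beta_j+\Z$. See \cite[Section 3]{Nak}, \cite[Section 4]{CB} and \cite[Section 2]{BL}.

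We will need three facts about the quiver with one vertex and $g$ loops. Let $v=k$, $w=r$, and let $m$ be the denominator of $\lambda$, with $m=\infty$ for irrational $\lambda$.
\begin{itemize}
\item[(Q1)] Let $g=0$ or $k=1$. Then $X=T^*\operatorname{Gr}(k,r)\times\C^{2g}$, and $\A_\lambda$ is simple for $\lambda\notin\Z$. Indeed, the slices are again cotangent bundles of Grassmannians, and there are no $\mathcal{O}$-coherent $D$-modules with a non-integral twist.
\item[(Q2)] Let $g=1$. The following results are from \cite{Gies}. We have $\A_\lambda=D(\C)\otimes\bar{\A}_\lambda$. For $kr>1$, the algebra $\bar{\A}_\lambda$ has a finite dimensional representation if and only if $m=k$. All nonzero quotients of $\A_\lambda$ have $\s=rk-j(rm-1)$ with $0\leqslant j\leqslant k/m$. The simples in a suitable category $\mathcal{O}$ are labelled by the $r$-multipartitions $\tau$ of $k$. They satisfy $\s(L(\tau))=rk-|\tau'|(rm-1)$, where $\tau^{(1)}=m\tau'+\tau''$ is the division with remainder. (For a simple holonomic module, $\s$ equals the GK dimension, \cite{B_ineq}.)
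\item[(Q3)] Let $g,k\geqslant 2$. Then $\Spr$ has no summand supported on the minimal leaf $\C^{2g}$. Indeed, by \cite[Theorem 6.3]{CB}, the fiber $\rho^{-1}(0)$ is covered by pieces of dimension at most $n+\sum m_jm_{j+1}-g\sum m_j^2$, where $(m_j)$ runs over the compositions of $k$. This number is at most $n-1-(g-1)k<n-g$.
\end{itemize}

\subsection{The Maulik-Okounkov Lie algebra}\label{SS_MO}
Set $\V:=\bigoplus_v\V[v]$, where $\V[v]:=H^*(X(v,w))$. The Lie algebra $\g=\g_Q$ of \cite[Section 5.3]{MO} acts on $\V$. We set the equivariant parameters to zero, and we index the root spaces so that $\g_{-\beta}$ maps $\V[v]$ to $\V[v+\beta]$.

By \cite{BD,DHS}, $\g$ is a generalized Kac-Moody algebra, $\dim\g_{\pm\beta}=A_\beta(1)$, where $A_\beta$ is the Kac polynomial, and $\V$ is a direct sum of irreducible integrable highest weight modules. So the root spaces and $\V$ carry positive definite contravariant forms, \cite[Chapter 11]{Kac}. In particular, for any set $S$ of positive roots,
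\begin{equation}\label{eq:unitary}
\V=\{x\in\V\,|\,\g_\gamma x=0\text{ for all }\gamma\in S\}\oplus\sum_{\gamma\in S}\g_{-\gamma}\V.
\end{equation}

Fix an auxiliary framing $w'$ with all $w_i'\geqslant 2$. Let $\V'$ be the corresponding module and let $1'\in\V'[0]$ be its vacuum vector. The torus $\T=\C^\times$ rescaling the second part of the framing acts on $\tilde X:=X(v,w+w')$. The action is free away from the fixed components
$$Z_\gamma:=X(v-\gamma,w)\times X(\gamma,w').$$
Note that $Z_0=X(v,w)$. The $R$-matrix of the stable envelopes has the form $1+\frac{\epsilon}{u}\rr+O(u^{-2})$, where $\epsilon$ is the weight of the symplectic form and $u$ is the equivariant parameter of $\T$. For $\gamma\neq0$, let $\rr_\gamma$ be the block of $\rr$ going from $Z_\gamma$ to $Z_0$, and let $\rr_{-\gamma}$ be the block in the opposite direction. Up to signs,
$$\rr_\gamma=\sum_a f_a\otimes e_a,\qquad \rr_{-\gamma}=\sum_a e_a\otimes f_a$$
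for dual bases $e_a\in\g_\gamma$, $f_a\in\g_{-\gamma}$, and $e_af_b1'=\delta_{ab}(w'\cdot\gamma)1'$, \cite[Section 5.3]{MO}. Hence
\begin{equation}\label{eq:r}
\rr_\gamma(x\otimes f1')=\pm(w'\cdot\gamma)fx,\qquad x\in\V[v-\gamma],\ f\in\g_{-\gamma}.
\end{equation}
The image of $\rr_\gamma$ is $\g_{-\gamma}\V[v-\gamma]$, and the kernel of $\rr_{-\gamma}$ is the joint kernel of $\g_\gamma$.

\section{Cell projectors}\label{S_proj}
\subsection{Main result}
In this section $X$ is an arbitrary conical symplectic resolution. Let $R:=K_0(\HC(\A))$, with the product given by $\otimes^L_\A$. Let $R_{\leqslant i}$ be the ideal spanned by the bimodules with $\s\leqslant i$. Let $\Cat$ be one of the following categories: $\A\operatorname{-mod}$, a category $\mathcal{O}$, or a category of Steinberg $\A$-$\A'$-bimodules. Let $\Cat_{\leqslant i}$ be the subcategory of objects with $\s\leqslant i$.

\begin{Thm}\label{Thm:proj}
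The ideal $R_{\leqslant i}$ has a unit $e_{\leqslant i}$. The map $K_0(\Cat_{\leqslant i})\rightarrow K_0(\Cat)$ is injective, and its image is $e_{\leqslant i}K_0(\Cat)$. Moreover, the element $\partial:=\sum_i i(e_{\leqslant i}-e_{\leqslant i-1})$ has the following properties.
\begin{enumerate}
\item We have $\partial[\B]=[\B]\partial$ for every Steinberg bimodule $\B$.
\item For a product of two resolutions, $\partial=\partial\otimes1+1\otimes\partial$.
\end{enumerate}
\end{Thm}

The main point is that the class of a suitable quotient of $\A$ supported on $\overline{\Leaf}$ acts invertibly on the modules supported on $\overline{\Leaf}$, modulo smaller supports. Its eigenvalues turn out to be eigenvalues of Euler forms on the slice, twisted by monodromy.

\subsection{Equivariant Euler forms}
\begin{Prop}\label{Prop:pos}
Let $g$ be an automorphism of finite order of $(X,\A_\lambda^\theta)$ commuting with the contracting action. Let $L,L'$ run over the $g$-stable finite dimensional irreducible $\A$-modules, each equipped with an action of $\Gamma:=\langle g\rangle$. Then the matrix $\sum_j(-1)^j\tr(g,\Ext_\A^j(L,L'))$ is Hermitian and positive definite.
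\end{Prop}
\begin{proof}
Up to a positive factor, this is the Gram matrix of the classes $\sum_\psi\psi(g)^{-1}[L\otimes\psi]$ for the Euler form $\chi$ of $\A\#\Gamma$. Here $\psi$ runs over the characters of $\Gamma$. So it is enough to show that $\chi$ is symmetric and positive definite on the integral $K_0$ of finite dimensional $\A\#\Gamma$-modules.

{\it Step 1}. Let $h\in\Gamma$ and let $Z$ be a component of $X^h$, of dimension $2m$. It is symplectic and $\C^\times$-stable. On the preimage of a leaf, the symplectic form of $X$ is pulled back from the leaf. It follows that $Z\rightarrow Y$ is semismall, so $Z$ is itself a conical symplectic resolution. Therefore $H^*(Z)$ lives in even degrees $\leqslant 2m$. Also, $(-1)^m$ times the intersection form on $H_{2m}(Z)=H^{2m}_c(Z)$ is positive definite, \cite[Section 2.1]{dCM}. In particular, $H_c^{2m}(Z)\rightarrow H^{2m}(Z)$ is injective.

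A class $x$ degenerates to a class $\gr x$ of $\Gamma$-equivariant sheaves supported on $\rho^{-1}(0)$, and this does not change $\chi$. The Chern character of the trace of $h$ on $(\gr x)|_Z$ lies in $H^{\geqslant 2m}_c(Z)$. Let $c_{h,Z}(x)$ be its component of degree $2m$. In the Lefschetz-Riemann-Roch formula only these components contribute, so
$$\chi(x,x')=\frac{1}{|\Gamma|}\sum_{h,Z}\frac{(-1)^m\,\overline{c_{h,Z}(x)}\cdot c_{h,Z}(x')}{\det(1-h,N_{Z/X})}.$$
The denominators are positive because $N_{Z/X}$ is symplectic. So $\chi$ is symmetric and semidefinite. Suppose $\chi(x,x)=0$. Then all $c_{h,Z}(x)$ vanish. Hence the orbifold Chern character of $\gr x$ is zero in $\bigoplus_hH^*(X^h)$. We need to deduce that $x=0$.

{\it Step 2}. Let $\mathcal{W}_\hbar$ be the analytification of the formal quantization of $X$, and set $\mathcal{W}:=\mathcal{W}_\hbar[\hbar^{-1}]$, $\K:=\C((\hbar))$. We use three facts about the sheaf of algebras $\mathcal{W}\#\Gamma$ on $X/\Gamma$.
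\begin{itemize}
\item[(a)] Its sheaf of Hochschild chains is the $\Gamma$-invariant part of $\bigoplus_{h,Z}\K_Z[\dim Z]$. This is the computation for the Weyl algebra, \cite{AFLS,NPPT}.
\item[(b)] A perfect complex has a Chern character in negative cyclic homology, which lifts its Hochschild class. Reduction modulo $\hbar$ is an isomorphism on the periodic cyclic homology of $\mathcal{W}_\hbar\#\Gamma$, by Goodwillie's rigidity theorem. See \cite{BNT}.
\item[(c)] A coherent module $\mathcal{M}$ with compact support has a Hochschild class with compact support. Its pairing with the class of a global section $a$ is $\tr(a,R\Gamma(\mathcal{M}))$, see \cite[Chapter 4]{KS} and \cite{P}.
\end{itemize}
Localize $x$ and choose $\mathcal{W}_\hbar$-lattices. By (b) and Step 1, the periodic Chern character of $x$ vanishes. By (a), the global Hochschild homology is concentrated in even degrees. So negative cyclic homology embeds into periodic cyclic homology, and the Hochschild class of $x$ in $\bigoplus H^{\dim Z}(Z,\K)$ vanishes. By Step 1, so does its class in $\bigoplus H_c^{\dim Z}(Z,\K)$. By (c), the character of $x$ on $\A\#\Gamma$ is zero. Thus $x=0$.
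\end{proof}

\subsection{Monodromy along a leaf}\label{SS_mon}
Fix $y\in\Leaf$. Let $f\in\A_\hbar$ and let $\gamma$ be a trajectory of its Hamiltonian vector field in $\Leaf$, defined on a disc with coordinate $t$. Let $\mathcal{O}$ be the sheaf of holomorphic functions on the disc, and let $\mathfrak{m}_\gamma\subset\mathcal{O}\otimes\A_\hbar$ be the kernel of the evaluation along $\gamma$. The operator $\partial_t+D_f$ preserves $\mathfrak{m}_\gamma$. So it gives a connection on each of the coherent sheaves $(\mathcal{O}\otimes\B_\hbar)/\mathfrak{m}_\gamma^N(\mathcal{O}\otimes\B_\hbar)$.

Parallel transport identifies the completions of $\A_\hbar$, and of all $\B_\hbar$, at the points of $\gamma$. By construction, it is functorial in $\B$, it is compatible with tensor products and Tor's, and it lifts to the quantization of $X$. The commutator $[\eu,D_f]$ has the form $D_{f'}$. So the transport changes $\eu$ by an operator $D_a$, where $a$ does not depend on $\B$.

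Any two points of $\Leaf$ are joined by a chain of trajectories. Let $\Pi$ be the group generated by the transports along closed chains based at $y$ and by the {\it inner} automorphisms $\exp(D_a)$, where $D_a$ preserves the maximal ideal of $\widehat{\A}$. It acts on all $\widehat{\B}$ simultaneously.

\begin{Lem}\label{Lem:descent}
Let $N\subset\widehat{\B}$ be a sub-bimodule stable under $\Pi$ and $\eu$. Suppose that $E:=\widehat{\B}/N$ has no $\hbar$-torsion and that $E/\hbar E$ is supported on $\Leaf$. Then $N=\widehat{\B'}$ for a sub-bimodule $\B'\subset\B$ with $\VA(\B/\B')\subset\overline{\Leaf}$.
\end{Lem}
\begin{proof}
This is clear if $\Leaf$ is a point, so we assume it is not. Let $E_0$ be the image of $\B_\hbar$ in $E$, and put $E_k:=\hbar^{-k}E_0\cap E$. Let $G_k$ be the image of $E_k$ in $E/\hbar E$. This is a finitely generated graded Poisson $\C[Y]$-module. The module $E/\hbar E$ is free of finite rank over $\C[[U]]$. So $G_k$ has no associated primes other than the ideal of $\overline{\Leaf}$.

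We claim that the surjection $G_k^{\wedge_y}\rightarrow E/\hbar E$ is injective. Let $G\subset G_k$ be the annihilator of the ideal of $\overline{\Leaf}$. It restricts to a vector bundle on $\Leaf$. If the kernel is nonzero, then so is its intersection $K$ with $G^{\wedge_y}$. The submodule $K$ is stable under the Hamiltonian derivations, under $\Pi$ and under $\eu$. Hence parallel transport extends it to a $\C^\times$-stable holomorphic subbundle of $G|_{\Leaf}$.

In a homogeneous rational frame, the ratios of the Pl\"ucker coordinates of this subbundle are homogeneous meromorphic functions on $\Leaf$. The boundary $\partial\Leaf$ has codimension at least $2$. So these functions extend to the normalization of $\overline{\Leaf}$ by Levi's theorem, and they are rational by Chow's theorem. Thus the subbundle is algebraic, and $K$ contains a nonzero element of $G$. This contradicts $G\subset E/\hbar E$ and proves the claim.

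It follows that the Poisson modules $G_k/G_0$ are supported on $\partial\Leaf$. So all $G_k$ lie in the module of sections of $G_0$ over $Y\setminus\partial\Leaf$. This module is finitely generated, again because of the codimension condition. The graded module $E_\infty:=\bigcup E_k$ is $\hbar$-adically separated, and $E_\infty/\hbar E_\infty=\bigcup G_k$. Therefore $E_\infty$ is finitely generated, and its completion is $E$. So $E_\infty$ is the Rees bimodule of a good filtration on a quotient $\B/\B'$ with the required properties.
\end{proof}

The embedding of $U$ into $\widehat{\A}$ is unique up to an inner automorphism, \cite[Section 3.2]{perv}. So $\Pi$ is generated by the inner automorphisms and the pointwise stabilizer of $U$. This stabilizer acts on $\widehat{\underline{\A}}$ and on all $\widehat{\underline{\B}}$. Let $\Pi'$ be the group generated by it and by $\vartheta:=\exp(2\pi\sqrt{-1}\,\underline{\eu})$. The element $\vartheta$ is trivial on $\widehat{\underline{\A}}$ but may be nontrivial on bimodules.

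The algebra $\underline{\A}$ has finitely many finite dimensional irreducible modules, \cite{B_ineq}. Let $\underline{\J}$ be the intersection of their annihilators. Extension of scalars to $\K$ gives all finite dimensional irreducible modules over $\widehat{\underline{\A}}[\hbar^{-1}]$. So the completion of $\underline{\J}$ is $\Pi'$-stable. By Lemma \ref{Lem:descent}, there is a quotient $\A_\Leaf=\A/\I_\Leaf$ with
\begin{equation}\label{eq:AL}
\VA(\A_\Leaf)\subset\overline{\Leaf},\qquad(\A_\Leaf)_\dagger=\underline{\A}/\underline{\J}.
\end{equation}
We take the largest such $\I_\Leaf$, although the proof of Theorem \ref{Thm:proj} uses only (\ref{eq:AL}).

Let $\mathfrak{T}$ be the category of HC $\A_\Leaf$-bimodules modulo those supported on $\partial\Leaf$. The functor $\bullet_\dagger$ is faithful on $\mathfrak{T}$, and the algebra $\underline{\A}/\underline{\J}$ is semisimple. So the objects of $\mathfrak{T}$ have finite length and $\otimes_{\A_\Leaf}$ is exact on $\mathfrak{T}$. This makes $K_0(\mathfrak{T})$ into a ring.

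For $\B\in\mathfrak{T}$, set $W_\B:=\widehat{\underline{\B}}[\hbar^{-1}]$. For $g\in\Pi'$, choose an action of $g$ on each $g$-stable finite dimensional irreducible $\widehat{\underline{\A}}[\hbar^{-1}]$-module $L$. Define the matrix
$$t_g(\B)_{L,L'}:=\tr\bigl(g,\ L^*\otimes W_\B\otimes L'\bigr),$$
where the tensor products are over $\widehat{\underline{\A}}$. Each $t_g$ is a unital ring homomorphism from $K_0(\mathfrak{T})$ to a matrix algebra over $\K$.

\begin{Lem}\label{Lem:char}
The homomorphisms $t_g$, $g\in\Pi'$, are jointly injective.
\end{Lem}
\begin{proof}
Let $\B=\bigoplus\B_j$ be a finite sum of pairwise non-isomorphic simple objects. Let $\mathcal{E}\subset\End_\K(W_\B)$ be the $\K$-algebra generated by $\Pi'$ and the two actions of $\widehat{\underline{\A}}$. It is stable under $[\underline{\eu},\cdot]$, because conjugation by $\Pi'$ changes $\underline{\eu}$ by operators $D_a$.

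Choose a logarithm of $\vartheta$ in $\C[\vartheta]\subset\mathcal{E}$. Then $\underline{\eu}-\frac{1}{2\pi\sqrt{-1}}\log\vartheta$ is a regular singular connection on $W_\B$ with trivial monodromy, and it preserves $\mathcal{E}$. Taking horizontal sections, we get $W_{\B_j}=W_j\otimes\K$ and $\mathcal{E}=\mathcal{E}_0\otimes\K$. An $\mathcal{E}_0$-submodule of $\bigoplus W_j$ spans a sub-bimodule stable under $\Pi'$ and $\underline{\eu}$. By Lemma \ref{Lem:descent}, it comes from a subobject of $\B$. So the $W_j$ are irreducible and pairwise non-isomorphic, and their characters are linearly independent. These characters are determined by the matrices $t_g(\B_j)$.
\end{proof}

Set $T_j:=\Tor_j^\A(\A_\Leaf,\A_\Leaf)$ and $\varepsilon:=\sum_j(-1)^j[T_j]\in K_0(\mathfrak{T})$.

\begin{Lem}\label{Lem:poly}
There is $q_\Leaf\in\Z[z]$ with $q_\Leaf(0)\neq0$ and $q_\Leaf(\varepsilon)=0$.
\end{Lem}
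\begin{proof}
We have $t_g(\varepsilon)_{L,L'}=\sum_j(-1)^j\tr(g,\Tor_j(L^*,L'))$. This depends only on the automorphism of $\widehat{\underline{\A}}$ given by $g$.

Let $\mathbf{G}$ be the group of automorphisms of $\widehat{\underline{\A}}$ preserving the line $\C\hbar$, and let $\mathbf{G}_1$ be the stabilizer of $\hbar$. Both are extensions of algebraic groups by pro-unipotent ones. Every Poisson derivation of the formal slice is Hamiltonian, see the proof of \cite[Lemma 3.3]{perv} and \cite[Lemma 2.15]{orbit}. By induction on the powers of $\hbar$, every $\C[[\hbar]]$-linear derivation of $\widehat{\underline{\A}}$ has the form $D_a$. So $\mathbf{G}_1^\circ$ is generated by inner automorphisms.

An automorphism $\exp(D_a)$ acts on $\bigoplus_jW_{T_j}$ as a conjugation by a unit of $(\underline{\A}/\underline{\J})\otimes\K$. Indeed, $D_a$ preserves a lattice. So on each class of irreducibles linked by the $T_j$, we can subtract a scalar from $\hbar^{-d}a$ so that its eigenvalues have no poles, and then exponentiate. It follows that the conjugacy class of $t_g(\varepsilon)$ depends only on the component $g\mathbf{G}_1^\circ$. There are finitely many components.

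Choose a Levi subgroup of $\mathbf{G}$ and a maximal torus $\mathbf{T}$ in it containing the contracting torus. Each component of $\mathbf{G}_1$ contains an element of finite order normalizing $\mathbf{T}$. Let $g_1\in g\mathbf{G}_1^\circ$ be such an element. It commutes with the sum of the $g_1$-conjugates of the contracting cocharacter, and this sum is again contracting. Using it changes the filtration on $\underline{\A}$ but not the algebra or its translation bimodules. The element $g_1$ lifts to the quantization of the resolved slice, because $g$ and the inner automorphisms do. So Proposition \ref{Prop:pos} applies to $g_1$.

Since $\Tor_j(L^*,L')=\Ext^j(L',L)^*$, we conclude that the eigenvalues of all $t_g(\varepsilon)$ lie in a finite set of nonzero algebraic numbers. The sizes of these matrices are bounded. Now apply Lemma \ref{Lem:char}.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:proj}}\label{SS_proof_proj}
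{\it Step 1}. Let $\B$ be a HC $\A_\Leaf$-bimodule. The natural map
$$\B\otimes_{\A_\Leaf}\Hom_{\A_\Leaf^{opp}}(\B,\A_\Leaf)\rightarrow\End_{\A_\Leaf^{opp}}(\B)$$
becomes an isomorphism under $\bullet_\dagger$. So there is an ideal $\I'$, with $\VA(\A/\I')\subset\partial\Leaf$, whose elements act on $\B$ by maps that factor through free right $\A_\Leaf$-modules. Then $\I'$ kills $\Tor_{>0}^{\A_\Leaf}(\B,M)$ for every $\A_\Leaf$-module $M$.

For a closed union of leaves $Z$, let $\Cat_Z$ consist of the $M\in\Cat$ with $\VA(\A/\Ann M)\subset Z$. By the previous paragraph, $K_0(\mathfrak{T})$ acts on the $K_0$ of the $\A_\Leaf$-modules in $\Cat$ modulo $\Cat_{\partial\Leaf}$. Also, the change of rings spectral sequence gives $\Tor_j^\A(\A_\Leaf,M)\cong T_j\otimes_{\A_\Leaf}M$ modulo $\Cat_{\partial\Leaf}$. Thus $[\A_\Leaf]\in R$ acts as $\varepsilon$. By Lemma \ref{Lem:poly},
\begin{equation}\label{eq:key}
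q_\Leaf([\A_\Leaf])[M]\in\im K_0(\Cat_{\partial\Leaf})\quad\text{whenever }\I_\Leaf M=0.
\end{equation}
This holds already in $K_0(\Cat_{\overline{\Leaf}})$.

{\it Step 2}. Let $\Leaf$ be open in $Z$ and let $\J$ be an ideal with $\VA(\A/\J)\subset Z$. Then $\J_\dagger\supset\underline{\J}^N$ for some $N$. So $(\I_\Leaf^N+\J)/\J$ is supported on $Z\setminus\Leaf$. Hence every $M\in\Cat_Z$ is filtered by $\A_\Leaf$-modules and an object of $\Cat_{Z\setminus\Leaf}$. By induction, we also see that $\J$ contains a product of ideals $\I_{\Leaf'}$ with $\Leaf'\subset Z$.

Define $e_{\leqslant i}$ by
$$1-e_{\leqslant i}:=\prod_{\dim\Leaf\leqslant 2i}q_\Leaf([\A_\Leaf])/q_\Leaf(0),$$
where larger leaves stand further to the right. Then $e_{\leqslant i}$ is a combination of complexes of bimodules with $\s\leqslant i$. So it gives a map $K_0(\Cat)\rightarrow K_0(\Cat_{\leqslant i})$. By (\ref{eq:key}), this map is left inverse to the natural one. This proves the statement about $K_0(\Cat_{\leqslant i})$.

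The same argument, applied to HC bimodules, shows that $e_{\leqslant i}$ is a left unit in $R_{\leqslant i}$. By symmetry there is also a right unit, and the two coincide. We record that
\begin{equation}\label{eq:gen}
R_{\leqslant i}=\sum_{\dim\Leaf\leqslant2i}[\A_\Leaf]R.
\end{equation}

{\it Step 3}. For a Steinberg bimodule $\B$, the classes $e_{\leqslant i}[\B]$ and $[\B]e_{\leqslant i}$ are combinations of bimodules with $\s\leqslant i$. So both are equal to $e_{\leqslant i}[\B]e_{\leqslant i}$. This proves (1).

For a product of two resolutions, the algebra $\A_{\Leaf_1}\otimes\A_{\Leaf_2}$ satisfies (\ref{eq:AL}) for the leaf $\Leaf_1\times\Leaf_2$. The spectral projector of $\partial\otimes1+1\otimes\partial$ for the eigenvalues $\leqslant i$ lies in $R_{\leqslant i}$ and fixes the generators in (\ref{eq:gen}). So it is the unit of $R_{\leqslant i}$. This proves (2). \qed

\subsection{Reduction to walls}
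Let $\Spr_{\leqslant i}\subset\Spr$ be the image of $\CC(e_{\leqslant i})$. It is the sum of the images of the $\CC(\B)$ with $\s(\B)\leqslant i$. It does not change under wall-crossing and integral shifts of $\lambda$.

For a wall $\Upsilon$, let $\Spr^\Upsilon_{\leqslant i}$ be the sum of the images of the cycles $\CC(\B_{\lambda'})$. Here $\lambda'$ is a dominant parameter, for some chamber, with integral difference from $\lambda$. Further, $\B$ is a quotient of $\A_{\lambda'+\Upsilon}$ for which $\lambda'$ is Zariski generic, and $\s(\B_{\lambda'})\leqslant i$.

\begin{Lem}\label{Lem:spread}
Let $\lambda$ be Zariski generic in $\lambda+\Upsilon$. If a HC bimodule $\B$ lies in $\Cat_i^\Upsilon$ as a left module, then $\im\CC(\B)\subset\Spr_{\leqslant i}^\Upsilon$.
\end{Lem}
\begin{proof}
Apply Section \ref{SS_proof_proj} at a Weil generic point of $\lambda+\Upsilon$. The ideals $\I_\Leaf$ are canonical, so they are specializations of ideals of $\A_{\lambda+\Upsilon}$. Consider the following statements.
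\begin{itemize}
\item $\I_i^\Upsilon$ contains a product of ideals $\I_\Leaf$ with $\dim\Leaf\leqslant 2i$.
\item For $\dim\Leaf=2j$, the equality $q_\Leaf(\varepsilon)=0$ follows from a finite list of exact sequences of HC $\A_\Leaf$-bimodules, if we disregard the terms killed by $\I_{j-1}^\Upsilon$.
\item On each bimodule in this list, and on the bimodules $\Tor_k^\A(\A_\Leaf,\A_\Leaf)$, the generators of $\I^\Upsilon_{j-1}$ act by maps that factor through free right modules of finite rank.
\end{itemize}
They involve finitely many finitely presented bimodules and maps. By generic freeness, they remain true at a Zariski generic point. There, the argument of Step 1 gives (\ref{eq:key}) with $\Cat_{\partial\Leaf}$ replaced by $\Cat^\Upsilon_{j-1}$. By induction on $i$, the class $[\B]$ is a sum of right multiples of the classes of the specialized algebras $\A_\Leaf$ with $\dim\Leaf\leqslant2i$. The claim follows from (CC1).
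\end{proof}

\begin{Prop}\label{Prop:walls}
For every wall $\Upsilon_1$ and every $i<n$, we have
$$\Spr_{\leqslant i}\subset\Spr^{\Upsilon_1}_{\leqslant i}+\sum_{\Upsilon\neq\Upsilon_1}\Spr^{\Upsilon}_{\leqslant n-1}.$$
\end{Prop}
\begin{proof}
Choose a shortest gallery $C_0,\ldots,C_N=-C_0$ that starts by crossing $\Upsilon_1$. Let $\WC_k$ be the functor from $C_{k-1}$ to $C_k$ and let $\Upsilon_k$ be the wall it crosses. Put $\Phi_k:=\WC_N\circ\ldots\circ\WC_{k+1}$.

Let $\B$ be a HC bimodule with left parameter in $C_k$ and $H_0(\Phi_k\B)=0$. We claim that $\im\CC(\B)\subset\sum_{l>k}\Spr_{\leqslant n-1}^{\Upsilon_l}$. For $k=N$ we have $\B=0$. In general,
\begin{equation}\label{eq:alt}
\CC(\B)=\sum_q(-1)^q\CC(H_q(\WC_{k+1}\B)).
\end{equation}
The terms with $q>0$ are covered by (W1) and Lemma \ref{Lem:spread}. By right exactness, the term with $q=0$ is killed by $H_0\circ\Phi_{k+1}$. So the claim follows by descending induction on $k$.

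Now let $\B$ be a HC bimodule with left parameter in $C_0$ and $\s(\B)\leqslant i$. It lies in $\Cat_j^{\Upsilon_1}$ for some $j\geqslant i$. We show by induction on $j$ that $\im\CC(\B)$ lies in the right hand side of the proposition. For $j=i$, this is Lemma \ref{Lem:spread}.

Let $j>i$ and use (\ref{eq:alt}) with $k=0$. The terms with $q<n-j$ vanish. The bimodule $\B':=H_{n-j}(\WC_1\B)$ satisfies $H_0(\Phi_1\B')=H_{n-j}(\Phi_0\B)$, which is zero by (W2) and (W3). So the claim above applies to $\B'$. The remaining terms lie in $\Cat_{j-1}^{\Upsilon_1}$ and have $\s\leqslant i$. The same is true for the homology of their images under $\WC_1^{-1}$, and the inductive assumption applies to those.
\end{proof}

\section{Support filtrations for quiver varieties}\label{S_quiver}
\subsection{Main result}
Fix a quiver $Q$, a framing $w$ and $\lambda\in\C^{Q_0}$. Let $\n_\lambda^{\pm}$ be the sum of the spaces $\g_{\pm\beta}$ over the integral positive roots $\beta$. For such a root, set
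$$\cusp_\beta:=\{f\in\g_{-\beta}\,|\,[\g_\gamma,f]=0\text{ for all integral }0<\gamma<\beta\}.$$
This is the orthogonal complement of $[\n_\lambda^-,\n_\lambda^-]$ in $\g_{-\beta}$. So the spaces $\cusp_\beta$ generate $\n_\lambda^-$.

Recall the numbers $\s_\lambda(\beta)$ from (\ref{eq:weight}). Let $\V_i\subset\V$ be the span of the vectors $f_1\ldots f_kx$, where $f_j\in\cusp_{\beta_j}$, the vector $x\in\V[v_0]$ is killed by $\n_\lambda^+$, and
$$n(v_0)+\s_\lambda(\beta_1)+\ldots+\s_\lambda(\beta_k)=i.$$

\begin{Thm}\label{Thm:main}
We have $\V=\bigoplus_i\V_i$. Suppose that derived localization holds for $\A_\lambda(v,w)$. Then the leading terms of the Chern characters of the elements of $F_i\subset K_0(\A_\lambda(v,w)\operatorname{-mod})$ span $\bigoplus_{j\leqslant i}\V_j[v]$. In particular, $\dim F_i/F_{i-1}=\dim\V_i[v]$.
\end{Thm}

Let $\partial$ also denote the operator $\CC(\partial)$ on $\V$. By Theorem \ref{Thm:proj} and (CC2), we need to show that $\V_i$ is the eigenspace of $\partial$ with eigenvalue $i$.

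\subsection{Quantization of the classical $r$-matrix}
We use the notation of Section \ref{SS_MO}. The subscript $\p$ indicates families over $\p$. Let $\tilde Y_\p$ be the affinization of $\tilde X_\p$. For $\gamma\neq0$, set $\Sigma:=Z_{0,\p}\times_{\tilde Y_\p}Z_{\gamma,\p}$. The values of the moment map of $\T$ on $Z_{0,\zeta}$ and $Z_{\gamma,\zeta}$ differ by $\pm\zeta\cdot\gamma$. So $\Sigma$ lies over $\gamma^\perp$. By semismallness, $\dim\Sigma\leqslant D-1$, where $D:=\frac12(\dim Z_0+\dim Z_\gamma)+\dim\p$.

Let $\Lambda_\gamma\subset\tilde X_\p\times_\p Z_{\gamma,\p}$ be the closure of the attracting correspondence over the generic $\zeta$. The convolution $\Lambda_0^t\circ\Lambda_\gamma$ over $\p$ is defined by $\T$-localization. It is a class of dimension $D$ in the localized equivariant Borel-Moore homology of $\Sigma$. So it has the form
\begin{equation}\label{eq:c}
\Lambda_0^t\circ\Lambda_\gamma=u^{-1}c_\gamma+O(u^{-2})
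\end{equation}
for a cycle $c_\gamma$ of dimension $D-1$. We view $c_\gamma$ as a family of correspondences $c_{\gamma,\zeta}$, $\zeta\in\gamma^\perp$. Since $\Lambda_\gamma$ is defined over generic $\zeta$, these correspondences are compatible with the identifications for different $\theta$.

\begin{Lem}\label{Lem:r}
The following is true.
\begin{enumerate}
\item The specialization $c_{\gamma,0}$ acts on cohomology as $\pm\rr_\gamma$.
\item Let $\zeta\in\gamma^\perp$ be generic and let $y\in Y_\zeta\subset\tilde Y_\zeta$ have type $(v_0;\beta_1,k_1;\ldots)$. Near $y$, the correspondence $c_{\gamma,\zeta}$ is the product of the diagonal of $\C^{2n(v_0)}$ and $\bigoplus\pm c_{\underline{\gamma},0}$. Here $\underline{\gamma}$ runs over the dimension vectors of the slice quiver with $\sum\underline{\gamma}_j\beta_j=\gamma$, and the auxiliary framing is $(w'\cdot\beta_j)_j$.
\end{enumerate}
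\end{Lem}
\begin{proof}
Up to signs, $\Lambda_\gamma$ specializes to the stable envelope, and the transpose of a stable envelope is inverse to the opposite one, \cite[Sections 3.7, 4.4]{MO}. So the $\C^\times$-equivariant restriction of (\ref{eq:c}) to $0\in\p$ is a block of the $R$-matrix. The normal line to $\gamma^\perp$ has weight $\pm\epsilon$. Hence $c_\gamma$ restricts to $\pm\epsilon c_{\gamma,0}$. This proves (1).

The slice isomorphism for $\tilde X_\p$ at $y$ can be chosen $\T$-equivariant. The local model is the product of the slice family with split framing and a symplectic representation of $\T$ with fixed part $\C^{2n(v_0)}$. The latter factor contributes $\pm$ the diagonal to (\ref{eq:c}). The cycles $\Lambda$ are pulled back from the slice, since this is true over generic points of $\p$. The map from $\p$ to the parameter space of the slice is transversal to $\underline{\gamma}^\perp$. It sends $\gamma^\perp$ to $0$, because all $\beta_j$ are proportional to $\gamma$. This proves (2).
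\end{proof}

From now on we regard $\rr_\gamma=\pm c_{\gamma,0}$ as a morphism of perverse sheaves with target $\Spr$.

\begin{Prop}\label{Prop:quant}
Let $\gamma$ be integral. Then $\rr_\gamma$ and $\rr_{-\gamma}$ are linear combinations of characteristic cycles of Steinberg bimodules. All parameters of these bimodules lie in $\lambda+\Z^{Q_0}$, and the bimodules are Zariski generic members of families over hyperplanes parallel to $\gamma^\perp$.
\end{Prop}
\begin{proof}
We treat $\rr_\gamma$. The other case is obtained by exchanging $Z_0$ and $Z_\gamma$.

{\it Step 1}. The torus $\T$ grades the quantization $\tilde{\A}$ of $\tilde Y_\p$. Let $\A^\gamma$ denote a quantization of $\C[Z_{\gamma,\p}]$. By \cite[Section 5]{CWR}, there are filtered homomorphisms $\tilde{\A}^{\geqslant0}\rightarrow\A^\gamma$ and $\tilde{\A}^{\geqslant0}\rightarrow\A^0$ that quantize the restriction of functions. They vanish on the intersections of $\tilde{\A}^{\geqslant0}$ with $\tilde{\A}\tilde{\A}^{>0}$ and with $\tilde{\A}^{>0}\tilde{\A}$, respectively. The periods of the targets are the restricted periods shifted by $\pm\frac12c_1$ of the attracting normal bundle.

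For the comoment map $x\mapsto x_R$, this means that the parameters are shifted by integral vectors. For the same reason, the images $h_\gamma,h_0\in\C[\p]$ of the quantum Hamiltonian of $\T$ satisfy
\begin{equation}\label{eq:h}
h_0(\lambda)-h_\gamma(\lambda)\in\pm\lambda\cdot\gamma+\Z.
\end{equation}
Indeed, near $Z_\gamma$ this Hamiltonian differs by $\pm\lambda\cdot\gamma$ from a vector field $\sum m_ax_a\partial_a$ with $m_a\in\Z$, and reordering the factors adds an integer.

{\it Step 2}. Let $\mathcal{D}$ and $\mathcal{D}'$ be the underived localizations of the bimodules $\tilde{\A}\otimes_{\tilde{\A}^{\geqslant0}}\A^\gamma$ and $\A^0\otimes_{\tilde{\A}^{\geqslant0}}\tilde{\A}$. They are $\T$-equivariant and coherent. We choose the sign of the $\T$-action so that $\gr\mathcal{D}$ is supported on the pairs $(x,z)$ for which $\rho(x)$ is attracted to $\rho(z)$. Over each $\zeta$, this set has at most half the dimension of $\tilde X\times Z_\gamma$.

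Over a generic $\zeta$, the sheaf $\gr\mathcal{D}$ is a quotient of the structure sheaf of the smooth connected attracting variety. It is nonzero, because our bimodule maps onto $\A^\gamma$. By Gabber's theorem it is the whole structure sheaf. So the top-dimensional cycle of $\gr\mathcal{D}$ is $\Lambda_\gamma$. Similarly, that of $\gr\mathcal{D}'$ is $\Lambda_0^t$.

{\it Step 3}. Let $\mathcal{K}^j$ be the component of $\T$-weight $j$ in the derived convolution of $\mathcal{D}'$ and $\mathcal{D}$ along $\tilde X_\p$. The attracting locus of $\tilde X_\p$ is proper over that of $\tilde Y_\p$. The weight spaces in the functions on the latter are finite over $\C[\tilde Y_\p^\T]$. Hence $\gr\mathcal{K}^j$ has coherent homology supported on $\Sigma$, and then so does $\mathcal{K}^j$.

By the localization theorem in $K$-theory, $\sum_j[\gr\mathcal{K}^j]z^j$ is the expansion of a rational function with values in $K_0(\Sigma)$. Its only pole in $\C^\times$ is $z=1$, since $\T$ acts freely away from the fixed locus. Let $\varphi(z)$ be its image in the space of cycles of dimension $D-1$. The equivariant Riemann-Roch theorem and (\ref{eq:c}) give $\varphi(e^u)=\pm u^{-1}c_\gamma+O(1)$ as $u\rightarrow0$. Indeed, all other terms have total dimension less than $D$, so they contain cycles of dimension $D-1$ only with nonnegative powers of $u$. Thus $\varphi(z)$ is the sum of $\pm c_\gamma/(1-z)$ and a Laurent polynomial. So the characteristic cycle of $\mathcal{K}^j$ is $\pm c_\gamma$ for all $j$ in a half-line.

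{\it Step 4}. On the homology of the convolution, the grading operator equals $h_0-h_\gamma$. So the homology sheaves of $\mathcal{K}^j$ are families over the hyperplane $h_0-h_\gamma=j$. By (\ref{eq:h}) and the integrality of $\gamma$, we can choose $j$ in our half-line so that this hyperplane meets $\lambda+\Z^{Q_0}$. The intersection is then Zariski dense in the hyperplane. Twist the homology sheaves by quantized line bundles to make the parameters dominant, take derived global sections and specialize. The proposition follows from (CC3).
\end{proof}

Together with Theorem \ref{Thm:proj}, this gives, for integral $\gamma$,
\begin{equation}\label{eq:comm}
\partial\,\rr_\gamma=\rr_\gamma(\partial\otimes1+1\otimes\partial),\qquad\rr_{-\gamma}\,\partial=(\partial\otimes1+1\otimes\partial)\rr_{-\gamma}.
\end{equation}

\subsection{Slices in deformations}
We need to restrict ideals to slices at points of $Y_\zeta$ with $\zeta\neq0$. There is no Euler derivation at such points. The next lemma shows that this does not matter for characteristic cycles.

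\begin{Lem}\label{Lem:res}
Let $\Upsilon=\alpha^\perp$ for a root $\alpha$, and let $\B$ be a quotient of $\A_{\lambda+\Upsilon}$. Let $\zeta\in\Upsilon$ be generic and $y\in Y_\zeta$. Then there are simple HC bimodules $\underline{\B}_j$ over $\underline{\A}=\A_{\underline{\lambda}}(\underline{v},\underline{w})$ and $a_j\in\Q_{>0}$ with the following property. Near $y$, and up to the factor $\C^{2n(v_0)}$, we have
$$\CC_\zeta(\B)=\sum a_j\CC(\underline{\B}_j),\qquad\VA(\B)\cap Y_\zeta=\bigcup\VA(\underline{\B}_j).$$
\end{Lem}
\begin{proof}
Restrict the Rees algebra of $\B$ to the curve $\hbar\mapsto\zeta+\hbar^d\lambda$, complete it at $y$, split off the Weyl algebra and invert $\hbar$. We get a quotient of $\widehat{\underline{\A}}[\hbar^{-1}]$. Its characteristic cycle and support are the germs of $\CC_\zeta(\B)$ and of $\VA(\B)\cap Y_\zeta$.

We may assume that $\underline{\lambda}$ is dominant. Then bimodules localize exactly and faithfully on $\underline{X}^\theta\times\underline{X}^{-\theta}$. This remains true after completing and inverting $\hbar$: the translation bimodules stay invertible, and Serre's theorems hold on the formal neighborhood of the zero fiber. So every nonzero subquotient of the bimodule $\widehat{\underline{\A}}[\hbar^{-1}]$ gives a nonzero effective Lagrangian cycle on $\underline{X}^\theta\times\underline{X}^{-\theta}$. Hence this bimodule has finite length, and so does $\underline{\A}$.

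Let $\underline{\B}$ be a composition factor of $\underline{\A}$. The isotypic components of the socle of $\widehat{\underline{\B}}[\hbar^{-1}]$ are $\C^\times$-stable, because $\C^\times$ has no nontrivial finite quotients. So they are completions of sub-bimodules of $\underline{\B}$. Therefore $\widehat{\underline{\B}}[\hbar^{-1}]$ is a multiple of a simple bimodule. The lemma now follows from the Jordan-H\"older theorem.
\end{proof}

\begin{Lem}\label{Lem:raise}
For an integral positive root $\beta$, the eigenvalues of $\partial$ on $\g_{-\beta}1'$ are at most $\s_\lambda(\beta)$.
\end{Lem}
\begin{proof}
Take $v=\beta$ and $w=w'$. Then $\g_{-\beta}1'$ is the image of $\rr_\beta$. Consider one of the families from Proposition \ref{Prop:quant}, and let $\B$ be the quotient of the algebra by its left annihilator. A point of $Y_\zeta$ in the image of $\Sigma$ has trivial framed part. So, for generic $\zeta\in\beta^\perp$, the variety $\VA(\B)\cap Y_\zeta$ consists of strata with $v_0=0$. By Lemma \ref{Lem:fam}, it is enough to show that its dimension is at most $2\s_\lambda(\beta)$.

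Write $\beta=k\alpha$ with primitive $\alpha$. A stratum with $v_0=0$ has dimension $2\sum p(\beta_j)$, where all $\beta_j$ are multiples of $\alpha$. If $(\beta,\beta)\neq0$, this is at most $2p(\beta)$.

Let $(\beta,\beta)=0$. Then all $\beta_j$ equal $\alpha$, and the slice is a product of the varieties from (Q2) with framing $w'\cdot\alpha\geqslant2$. Apply Lemma \ref{Lem:res} to a point in an open stratum of $\VA(\B)\cap Y_\zeta$. We see that the algebra $\bar{\A}$ of each factor has a finite dimensional representation. So every $k_j$ equals the denominator $m$ of $\lambda\cdot\alpha$. The stratum therefore has dimension $2k/m=2\s_\lambda(\beta)$.
\end{proof}

By (\ref{eq:r}) and (\ref{eq:comm}), it follows that $\g_{-\beta}$ raises the eigenvalues of $\partial$ on $\V$ by at most $\s_\lambda(\beta)$.

\subsection{Proof of Theorem \ref{Thm:main}}
The next proposition gives the bounds in the other direction. The sums in it are over integral $\gamma$ with $0<\gamma\leqslant v$.

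\begin{Prop}\label{Prop:bounds}
For $X=X(v,w)$, the following is true.
\begin{enumerate}
\item $\Spr_{\leqslant n(v)-1}\subset\sum_\gamma\im\rr_\gamma$.
\item If $v$ is an integral root, then $\Spr_{\leqslant\s_\lambda(v)-1}\subset\sum_{\gamma\neq v}\im\rr_\gamma$.
\end{enumerate}
\end{Prop}
\begin{proof}
We argue for all $Q,w,w',\lambda$ at once. We use induction on $|v|:=\sum v_i$ and, for given $|v|$, descending induction on the size of the support of $v$. We may assume that all $v_i$ are positive and that $X$ is nonempty. We may also assume that there is at least one wall, since otherwise $\A_\lambda$ is simple. In (2), the formula for $n(v)$ shows that $\s_\lambda(v)\leqslant n(v)$.

{\it Step 1}. Let $\Upsilon=\alpha^\perp$ be a wall, $\zeta\in\Upsilon$ generic, and $\B$ a quotient of $\A_{\lambda+\Upsilon}$. Let $y\in Y_\zeta$ be a point whose slice satisfies the proposition. We claim that near $y$ the following holds, where $\gamma$ runs over the integral multiples of $\alpha$.
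\begin{itemize}
\item[(1$'$)] If generically $\s(\B)<n(v)$, then $\im\CC_\zeta(\B)\subset\sum_\gamma\im c_{\gamma,\zeta}$.
\item[(2$'$)] If $v$ is an integral root proportional to $\alpha$ and generically $\s(\B)<\s_\lambda(v)$, then $\im\CC_\zeta(\B)\subset\sum_{\gamma\neq v}\im c_{\gamma,\zeta}$.
\end{itemize}

Note that $\underline{\gamma}$ is integral for $\underline{\lambda}$ if and only if $\sum\underline{\gamma}_j\beta_j$ is integral for $\lambda$. So (1$'$) follows from (1) for the slice, by Lemmas \ref{Lem:fam}, \ref{Lem:r} and \ref{Lem:res}.

If $v_0\neq0$, or if $\underline{v}$ is not a root, then $c_{v,\zeta}$ vanishes near $y$, and (2$'$) follows from (1$'$). Otherwise, $\underline{v}$ is an integral root with $(\underline{v},\underline{v})=(v,v)$. If this number is zero, then the slice quiver is a disjoint union of Jordan quivers, so it has a single vertex and $v=\underline{v}\alpha$. In all cases we get $\s_{\underline{\lambda}}(\underline{v})=\s_\lambda(v)$. So (2$'$) follows from (2) for the slice.

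{\it Step 2}. Suppose that $Q$ has more than one vertex. All $\beta_j$ are multiples of $\alpha$ and $\sum k_j\beta_j\leqslant v$, so $|\underline{v}|<|v|$. Thus (1$'$) and (2$'$) hold on all of $Y_\zeta$. By semisimplicity, we can write $\CC_\zeta(\B)=\sum c_{\gamma,\zeta}\circ b_\gamma$ for some correspondences $b_\gamma$. Specializing to $\zeta=0$, we get
$$\Spr^{\alpha^\perp}_{\leqslant n(v)-1}\subset\sum_{\gamma\in\Z\alpha}\im\rr_\gamma,\qquad\Spr^{v^\perp}_{\leqslant\s_\lambda(v)-1}\subset\sum_{\gamma\neq v}\im\rr_\gamma.$$
Now Proposition \ref{Prop:walls} gives (1). It also gives (2): take $\Upsilon_1=v^\perp$ if this hyperplane is a wall, and any $\Upsilon_1$ if it is not.

{\it Step 3}. Suppose that $Q$ has one vertex and $g$ loops, and write $v=k$, $w=r$. Here $\Upsilon=0$. Away from the minimal leaf, a slice either has $|\underline{v}|<k$, or has $|\underline{v}|=k$ and several vertices. So, by Step 1 and (\ref{eq:gen}), both inclusions hold away from the minimal leaf. It remains to consider the summands of $\Spr$ supported on this leaf. They are constant sheaves on an affine space, so for them the inclusions can be checked on cohomology. By (Q3), there are no such summands if $g,k\geqslant2$.

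Let $g=0$ or $k=1$. Then (2) is trivial, because $\s_\lambda(v)=g$ and all nonzero modules have $\s\geqslant g$. If $\lambda\notin\Z$, then (1) is trivial by (Q1). Let $\lambda\in\Z$. The summand in question has rank one. For $g=0$, its cohomology is spanned by $f^k$ applied to the vacuum vector, where $f$ is the Chevalley generator of $\mathfrak{sl}_2$. For $k=1$, it is the image of the nonzero morphism $\rr_1$, which is supported over the minimal leaf. So (1) holds.

Let $g=1$. Then (2) is trivial by (Q2), and so is (1) if $rm=1$ or $m=\infty$. In the remaining cases, $\g_{-lm}$ raises $n(v)$ by $rlm$ and raises the eigenvalues of $\partial$ by at most $l<rlm$. So $(\n_\lambda^-\V)[k]\subset\CC(e_{\leqslant n-1})\V[k]$. Let us compare the codimensions of these two subspaces.

Here $\g$ is a Heisenberg algebra. So the generating function of the first codimension is $\prod_j(1-z^{mj})/(1-z^j)^r$. It counts the multipartitions $\tau$ with $\tau'=\varnothing$.

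The second codimension is the trace of $1-\CC(e_{\leqslant n-1})$ on $H^*(X)$. By \cite[Section 6]{BLPW}, the characteristic cycle identifies the $R$-module $K_0(\mathcal{O})$ with the top Borel-Moore homology of the attracting locus. After extending scalars, the latter becomes the localized equivariant cohomology of $X$. So our trace equals the trace on $K_0(\mathcal{O})$. By Theorem \ref{Thm:proj}, this is the number of simples in $\mathcal{O}$ with $\s=n$. By (Q2), they are also labelled by the $\tau$ with $\tau'=\varnothing$. So the two subspaces coincide, and (1) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
By (\ref{eq:comm}), the operator $\partial$ preserves the joint kernel of $\g_\gamma$ for every integral $\gamma$.

Let $x\in\V[v_0]$ be killed by $\n_\lambda^+$. Its $\partial$-eigencomponents are also killed by $\n_\lambda^+$. Those with eigenvalue less than $n(v_0)$ lie in $\n_\lambda^-\V$ by Proposition \ref{Prop:bounds}(1). So they vanish by (\ref{eq:unitary}). Hence $\partial x=n(v_0)x$.

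Let $f\in\cusp_\beta$. The vector $f1'$ is killed by $\g_\gamma$ for all integral positive $\gamma\neq\beta$, and so are its eigencomponents. Those with eigenvalue less than $\s_\lambda(\beta)$ vanish by Proposition \ref{Prop:bounds}(2) and (\ref{eq:unitary}). Those with larger eigenvalue vanish by Lemma \ref{Lem:raise}. So $f1'$ is an eigenvector with eigenvalue $\s_\lambda(\beta)$. Now (\ref{eq:r}) and (\ref{eq:comm}) give $[\partial,f]=\s_\lambda(\beta)f$ on $\V$.

Thus $\partial$ acts on $\V_i$ by $i$. The subspaces $\V_i$ span $\V$ by (\ref{eq:unitary}). So they are exactly the eigenspaces of $\partial$.
\end{proof}

\subsection{Application to Poincar\'e series}
Let $W_\lambda$ be the group generated by the reflections in the integral real roots. For $\sigma\in W_\lambda$ and a weight $\mu$, let $\sigma\bullet\mu$ be $\sigma\mu$ minus the sum of the integral positive real roots made negative by $\sigma^{-1}$. Let $\omega$ be the weight with $(\omega,\beta)=w\cdot\beta$. Choose bases in the spaces $\cusp_\beta$ for all imaginary $\beta$, and set
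$$N_\mu(t):=\sum_{\sigma\in W_\lambda}\sum_S\operatorname{sgn}(\sigma)(-1)^{|S|}\,t^{\s_\lambda(S)}\,e^{\sigma\bullet(\mu-\beta(S))}.$$
Here $S$ runs over the finite sets of basis vectors whose roots are orthogonal to each other and to $\mu$. We write $\beta(S)$ for the sum of these roots and $\s_\lambda(S)$ for the sum of the numbers (\ref{eq:weight}). Let $m_v$ be the dimension of the space of $\n_\lambda^+$-invariants in $\V[v]$. For each $v$, we take the support filtration at any regular parameter in $\lambda+\Z^{Q_0}$.

\begin{Cor}\label{Cor:series}
We have
$$\sum_{v,i}\dim(F_i/F_{i-1})\,t^ie^{\omega-v}=\sum_vm_v\,t^{n(v)}\,\frac{N_{\omega-v}(t)}{N_0(t)}.$$
The numbers $\dim\cusp_\beta$ are determined by the identity $N_0(1)=\prod_\beta(1-e^{-\beta})^{A_\beta(1)}$, where the product is over the integral positive roots. The numbers $m_v$ are determined by setting $t=1$, when the left hand side becomes the generating function of the Euler characteristics of the varieties $X(v,w)$, computed in \cite{H}.
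\end{Cor}
\begin{proof}
The contravariant form is positive definite on the root spaces of $\g_\lambda$. By \cite{Bo}, $\g_\lambda$ is a generalized Kac-Moody algebra, and the $\cusp_\beta$ are the spaces of its Chevalley generators. Being unitary, $\V$ is a direct sum of irreducible integrable $\g_\lambda$-modules with multiplicities $m_v$. The character formula, \cite[Section 11.13]{Kac}, respects any grading of the generators in which the real ones have degree zero. It remains to apply Theorem \ref{Thm:main}.
\end{proof}

For example, let $Q$ have one vertex and $g\geqslant2$ loops, let $w\geqslant1$, and let $\lambda$ have denominator $m$. Define numbers $c_k$ by $1-\sum_kc_kz^k=\prod_{m|k}(1-z^k)^{A_k(1)}$. Then the series equals
$$\frac{\sum_km_k\,t^{wk+(g-1)k^2}z^k}{1-\sum_kc_k\,t^{1+(g-1)k^2}z^k}.$$

\begin{Rem}
We have $\s_\lambda(\beta)=0$ exactly for real $\beta$, and $n(v_0)=0$ exactly for extremal weights. So $\V_0$ is generated from the extremal weight spaces by the integral real root vectors. This is the space $L_\omega^{\mathfrak{a}}$ of \cite[Conjecture 1.1]{BL} and \cite[Theorem 3.12]{perv}. For an affine quiver, the imaginary generators have weights $-lm\delta$, where $m$ is the denominator of $\lambda\cdot\delta$, and they have degree $l$. For the framing at the extending vertex, this is a branching rule of the kind predicted in \cite{E}.
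\end{Rem}

\end{document}
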